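\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\id}{\mathrm{id}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\title{Automorphism groups of free group factors and free products are not amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Giordano and Pestov, the automorphism group of the hyperfinite $II_{1}$ factor is an extremely amenable Polish group. We prove that if $M$ is a free group factor, or any free product of two diffuse separable tracial von Neumann algebras, then neither $\Aut(M)$ nor $\Out(M)$ is amenable as a Polish group. The same method applies to the centralizer of the Bernoulli shift $[0,1]^{G}$ of any countable non-amenable group $G$.
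\end{abstract}

\section{Introduction}

A topological group is amenable if each of its continuous actions on a nonempty compact space preserves a probability measure. It is extremely amenable if each such action fixes a point. In \cite{dlH}, de la Harpe characterized injective von Neumann algebras by the amenability of their unitary groups. Gromov and Milman \cite{GM} proved that $U(\ell^{2})$ is extremely amenable, and Giordano and Pestov \cite{GP} did the same for the unitary group of the hyperfinite $II_{1}$ factor $R$. Since inner automorphisms of $R$ are dense, $\Aut(R)$ is extremely amenable in the topology of pointwise $\|\cdot\|_{2}$-convergence.

This leaves the problem of deciding whether $\Aut(M)$ is amenable when $M$ is not hyperfinite. For the factor of an icc group with property (T), Connes \cite{Co80} showed that $\Inn(M)$ is open, so de la Harpe's theorem gives a negative answer. No such reduction is available for the free group factors. Their outer automorphism groups are very large, and the flexibility of their automorphisms is what drives the recent isomorphism theorems \cite{OAI, Sh, GW}. It does not help to exhibit a non-amenable closed subgroup, because every countable group is a discrete subgroup of $U(\ell^{2})$. To our knowledge, the problem has not been decided for any free group factor. We prove the following:

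\begin{thm*}
Let $M$ be $L(\F_{r})$ with $1<r\leq\infty$, or a free product of two diffuse tracial von Neumann algebras with separable preduals. Then the Polish groups $\Aut(M)$ and $\Out(M)$ are not amenable.
\end{thm*}

The obstruction comes from finitely many Nielsen automorphisms of $\F_{4}$, and it survives small perturbations of them (Theorem \ref{thm:main}). In particular, these automorphisms cannot be approximated simultaneously by the elements of a compact subgroup of $\Aut(L(\F_{\infty}))$. We also obtain a $C^{*}$-algebraic statement:

\begin{cor*}
For $4\leq m\leq\infty$, the group $\Aut(C^{*}_{r}(\F_{m}))$ is not amenable in the point-norm topology.
\end{cor*}

We do not decide whether $R$ is the only separable $II_{1}$ factor with an amenable automorphism group.

\subsection{Outline of the proof}

\paragraph{Exit times:} Let $a=(a_{1},\dots,a_{4})$ be free Haar unitaries generating a free factor of $M$, and fix a path $(\gamma_{t})_{t\geq0}$ in $\Aut(M)$ which starts at the identity. To $j\in\Aut(M)$ we attach the first time at which $\gamma_{t}$ has moved the tuple $j(a)$ by a definite amount, modulo unitary conjugation and scalars. This time need not depend on $j$ in a uniformly continuous way. However, if the amount is chosen at random, then the probability that one automorphism exits before another is uniformly continuous. Under an invariant mean, $j$ and a random neighbor $jg$ would be equally likely to exit first. We show that the neighbor exits first with probability at least $2/3$, for every $j$.

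\paragraph{Nielsen moves:} The reason is that a long random Nielsen move magnifies every perturbation of $j(a)$ which does not come from conjugation and scalars. This must hold uniformly over all $j$, about which we know almost nothing. The only input is the spectral gap of the conjugation action of $a$, which automorphisms preserve. Playing a deformation against spectral gap is Popa's idea. Our path is built from the rotation he used in \cite{Po07}, and the proof of Lemma \ref{lem:words} ends with an argument in the style of his intertwining technique \cite{Po06}.

\paragraph{Organization:} Section \ref{sec:prelim} fixes notation and recalls facts about amenability and free products. Section \ref{sec:nielsen} proves the expansion property of Nielsen moves. Section \ref{sec:main} compares exit times and deduces the results above. Section \ref{sec:bernoulli} treats Bernoulli shifts.

\section{Preliminaries}\label{sec:prelim}

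For a topological group $K$, let $\mathcal{U}(K)$ be the space of bounded real functions $f$ on $K$ such that
$$
\sup_{j\in K}|f(jk)-f(j)|\rightarrow 0 \quad\text{as } k\rightarrow 1.
$$
The group $K$ is amenable if and only if $\mathcal{U}(K)$ has a mean which is invariant under the right translations $f\mapsto f(\,\cdot\,g)$. This is the usual characterization by invariant means \cite{GH}, composed with inversion on $K$.

If $M$ is a $II_{1}$ factor with separable predual, $\Aut(M)$ is a Polish group under pointwise $\|\cdot\|_{2}$-convergence. We give $\Out(M)$ the quotient topology. It is Polish when $M$ has no nontrivial central sequences \cite{Co74}.

\begin{nota}
Let $(P,\tau)$ be a von Neumann algebra with a faithful normal tracial state. For $v,w\in U(P)$, set
$$
d(v,w)=\min_{z\in\T}\|v-zw\|_{2}=\bigl(2-2|\tau(vw^{*})|\bigr)^{1/2}.
$$
This is a bi-invariant pseudometric. Hence $d(v^{*},w^{*})=d(v,w)$, and
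$$
d(vw,v'w')\leq d(v,v')+d(w,w'),\qquad d(w,vwv^{*})\leq 2d(v,1).
$$
For tuples $x,y\in U(P)^{m}$, set
$$
\Delta(x,y)=\inf_{w\in U(P)}\ \max_{i}\ d(x_{i},wy_{i}w^{*}).
$$
The function $\Delta$ is unchanged if either tuple is conjugated by a unitary. It is $1$-Lipschitz in each tuple for the distance $\max_{i}\|x_{i}-x_{i}'\|_{2}$. Homomorphisms are applied to tuples entrywise.
\end{nota}

\begin{defn}
Let $\Lambda$ be a countable group with regular representation $\lambda$. A homomorphism $\pi:\Lambda\rightarrow U(P)$ is \emph{tempered} if the representation $\Ad\pi$ on $L^{2}(P)\ominus\C1$ is weakly contained in $\lambda$. That is,
$$
\Bigl\|\sum_{g}c_{g}\,\pi(g)v\pi(g)^{*}\Bigr\|_{2}\leq\Bigl\|\sum_{g}c_{g}\lambda(g)\Bigr\|\,\|v\|_{2}
$$
for all finitely supported $(c_{g})$ and all $v\in P$ with $\tau(v)=0$.
\end{defn}

\begin{rem}\label{rem:facts}
We will use the following standard facts.
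\begin{itemize}
\item[(1)] Temperedness passes to subgroups, to compositions with trace-preserving automorphisms of $P$, and to tracial ultraproducts. This is clear from the defining inequality.

\item[(2)] If $\Lambda$ is non-amenable and $\pi$ is tempered, every finite-dimensional $\Ad\pi$-invariant subspace of $L^{2}(P)$ lies in $\C1$. Indeed, a nonzero finite-dimensional representation $\kappa\prec\lambda$ would give $1\subset\kappa\otimes\overline{\kappa}\prec\lambda$.

\item[(3)] In a tracial free product $M=A*B*C$, the $A$-bimodule $L^{2}(M)\ominus L^{2}(A)$ is a multiple of $L^{2}(A)\otimes L^{2}(A)$. The $A$-$B$ bimodule $L^{2}(M)$ is a multiple of $L^{2}(A)\otimes L^{2}(B)$. Both statements follow from the decomposition into reduced words \cite{VDN}.

\item[(4)] If $\Lambda$ is a free group, the inclusion $\Lambda\subset U(L(\Lambda)*B)$ is tempered. On the orthogonal complement of $\ell^{2}(\Lambda)$, conjugation is a multiple of $\lambda$ by (3). On $\ell^{2}(\Lambda\setminus\{1\})$, it is a permutation representation whose stabilizers are cyclic, hence amenable.

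\item[(5)] If $g_{1},g_{2}$ freely generate a free group and $z_{1},z_{2}\in\T$, then
$$
\Bigl\|\frac14\sum_{i=1}^{2}\bigl(\overline{z_{i}}\lambda(g_{i})+z_{i}\lambda(g_{i})^{*}\bigr)\Bigr\|=\frac{\sqrt3}{2}.
$$
For $z_{1}=z_{2}=1$ this is due to Kesten \cite{Ke}. The general case follows by twisting $\lambda$ with a character.
\end{itemize}
\end{rem}

\section{Expansion under random Nielsen moves}\label{sec:nielsen}

Let $\Gamma$ be the free group with basis $a=(a_{1},a_{2},a_{3},a_{4})$. For $1\leq i\leq4$, let $\Lambda_{i}$ be the subgroup generated by the three $a_{l}$ with $l\neq i$. Let $\nu_{i}$ be the uniform probability measure on $\{1\}\cup\{a_{l}^{\pm1}:l\neq i\}$.

\begin{defn}
For $u\in\Lambda_{i}$, let $g_{i,u}\in\Aut(\Gamma)$ send $a_{i}$ to $ua_{i}$ and fix the other generators. Let $\mu_{n}$ be the law of $g_{i,u}$ when $i$ is uniform in $\{1,2,3,4\}$ and $u$ has law $\nu_{i}^{*n}$.
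\end{defn}

The measure $\mu_{n}$ is finitely supported, and it is symmetric because $g_{i,u}^{-1}=g_{i,u^{-1}}$. We fix $\delta=1/200$. The aim of this section is the following theorem.

\begin{thm}\label{thm:expand}
There is an integer $n\geq 1$ with the following property. Let $P$ be any tracial von Neumann algebra and let $\pi,\rho:\Gamma\rightarrow U(P)$ be homomorphisms, with $\pi$ tempered. If $\Delta(\pi(a),\rho(a))\geq\delta$, then
$$
\mu_{n}\bigl\{g:\ \Delta(\pi(g(a)),\rho(g(a)))\geq2\delta\bigr\}\geq\frac23 .
$$
\end{thm}

The proof needs two lemmas. The first says that two generators determine a conjugating unitary up to a scalar.

\begin{lem}\label{lem:pin}
Let $\pi$ be a tempered homomorphism from the free group on $g_{1},g_{2}$ to $U(P)$. If $v\in U(P)$ satisfies $d(\pi(g_{i}),v\pi(g_{i})v^{*})\leq\eta$ for $i=1,2$, then $d(v,1)\leq11\eta$.
\end{lem}

\begin{proof}
There are $z_{i}\in\T$ with $\|\pi(g_{i})v\pi(g_{i})^{*}-z_{i}v\|_{2}\leq\eta$. Therefore the operator
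$$
T=\frac14\sum_{i=1}^{2}\bigl(\overline{z_{i}}\Ad\pi(g_{i})+z_{i}\Ad\pi(g_{i})^{*}\bigr)
$$
satisfies $\|Tv-v\|_{2}\leq\eta$. It preserves $\C1$ and $L^{2}(P)\ominus\C1$, and on the latter its norm is at most $\sqrt3/2$ by Remark \ref{rem:facts}(5). So $v_{0}=v-\tau(v)1$ satisfies $(1-\sqrt3/2)\|v_{0}\|_{2}\leq\eta$. Finally,
$$
d(v,1)^{2}=2-2|\tau(v)|\leq2-2|\tau(v)|^{2}=2\|v_{0}\|_{2}^{2},
$$
and $\sqrt2/(1-\sqrt3/2)<11$.
\end{proof}

The second lemma turns rough agreement on many long words into close agreement on the generators.

\begin{lem}\label{lem:words}
Let $\Lambda$ be the free group with basis $x=(x_{1},x_{2},x_{3})$, and let $\nu$ be the uniform probability measure on $\{1,x_{1}^{\pm1},x_{2}^{\pm1},x_{3}^{\pm1}\}$. For every $\eta>0$ there is an $n\geq1$ with the following property. If $P$ is any tracial von Neumann algebra, $\pi,\rho:\Lambda\rightarrow U(P)$ are homomorphisms, $\pi$ is tempered, and
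$$
\nu^{*2n}\{g:\ d(\pi(g),\rho(g))\leq1\}\geq\frac1{81},
$$
then $\Delta(\pi(x),\rho(x))<\eta$.
\end{lem}

\begin{proof}
Any pair $\pi,\rho$ defines a unitary representation $\sigma(g)\xi=\pi(g)\xi\rho(g)^{*}$ on $L^{2}(P)$. Let $E$ be the projection onto $\C1$. Let $S=\sum_{g}\nu(g)\Ad\sigma(g)$, a self-adjoint contraction on the Hilbert space of Hilbert--Schmidt operators on $L^{2}(P)$. The numbers
$$
c_{k}(\pi,\rho)=\sum_{g}\nu^{*2k}(g)\,|\tau(\pi(g)\rho(g)^{*})|^{2}=\langle S^{2k}E,E\rangle
$$
are nonincreasing in $k$. Since $d(\pi(g),\rho(g))\leq1$ means $|\tau(\pi(g)\rho(g)^{*})|\geq1/2$, the hypothesis of the lemma gives $c_{k}(\pi,\rho)\geq1/324$ for all $k\leq n$.

Suppose the lemma fails for some $\eta$, and choose a counterexample $(P_{n},\pi_{n},\rho_{n})$ for each $n$. From now on let $P$ be the tracial ultraproduct of the $P_{n}$ along a free ultrafilter $\omega$, and let $\pi,\rho:\Lambda\rightarrow U(P)$ be the induced homomorphisms. Then $\pi$ is tempered and $c_{k}(\pi,\rho)\geq1/324$ for every $k$.

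By the spectral theorem, $S^{2}$ fixes a nonzero Hilbert--Schmidt operator. Now $S^{2}$ is a convex combination of the unitaries $\Ad\sigma(g)$ in which every $x_{i}$ has positive weight. By strict convexity, the fixed operator commutes with $\sigma(\Lambda)$. Consequently $\sigma$ has a nonzero finite-dimensional invariant subspace. Let $\xi_{1},\dots,\xi_{m}\in L^{2}(P)$ be an orthonormal basis of this subspace.

The element $h=\sum_{i}\xi_{i}\xi_{i}^{*}\in L^{1}(P)_{+}$ does not depend on the orthonormal basis, so
$$
\pi(g)h\pi(g)^{*}=\sum_{i}(\sigma(g)\xi_{i})(\sigma(g)\xi_{i})^{*}=h .
$$
By Remark \ref{rem:facts}(2), the spectral projections of $h$ are scalars. Thus $h=m1$ and every $\xi_{i}$ lies in $P$. The span of the elements $\xi_{i}\xi_{l}^{*}$ is then a finite-dimensional $\Ad\pi$-invariant subspace of $L^{2}(P)$. The same remark gives $\xi_{i}\xi_{l}^{*}=\tau(\xi_{i}\xi_{l}^{*})1$, which is $1$ if $i=l$ and $0$ otherwise. As $P$ is finite, each $\xi_{i}$ is unitary, and so $m=1$.

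We have found a unitary $w=\xi_{1}$ with $\pi(g)w\rho(g)^{*}\in\T w$ for all $g$. Represent $w$ by unitaries $w_{n}\in P_{n}$. Then
$$
\lim_{n\to\omega}\ \max_{i}\ d(\pi_{n}(x_{i}),w_{n}\rho_{n}(x_{i})w_{n}^{*})=0,
$$
which contradicts $\Delta(\pi_{n}(x),\rho_{n}(x))\geq\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expand}]
Take $n$ from Lemma \ref{lem:words} with $\eta=\delta/50$. Given $\pi$ and $\rho$ with $\Delta(\pi(a),\rho(a))\geq\delta$, put
$$
U_{i}=\{u\in\Lambda_{i}:\ \Delta(\pi(g_{i,u}(a)),\rho(g_{i,u}(a)))<2\delta\}.
$$
Call $i$ \emph{exceptional} if $\nu_{i}^{*n}(U_{i})\geq1/9$. We show that at most one index is exceptional. This suffices, because the complement of the set in the theorem then has measure at most $\frac14+\frac34\cdot\frac19=\frac13$.

\emph{\underline{Step 1}}: Let $i$ be exceptional. We claim that there is a unitary $w^{(i)}$ with
\begin{equation}\label{eq:three}
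d\bigl(\pi(a_{l}),w^{(i)}\rho(a_{l})w^{(i)*}\bigr)<\eta\quad\text{for all } l\neq i .
\end{equation}
For each $u\in U_{i}$, choose a unitary $w_{u}$ such that
$$
d(\pi(y),w_{u}\rho(y)w_{u}^{*})<2\delta\quad\text{for } y\in\{ua_{i}\}\cup\{a_{l}:l\neq i\}.
$$
Fix $u_{0}\in U_{i}$, and set $\rho'=\Ad w_{u_{0}}\circ\rho$ and $v_{u}=w_{u}w_{u_{0}}^{*}$. For $l\neq i$,
$$
d(\pi(a_{l}),v_{u}\pi(a_{l})v_{u}^{*})\leq d(\pi(a_{l}),v_{u}\rho'(a_{l})v_{u}^{*})+d(\rho'(a_{l}),\pi(a_{l}))<4\delta .
$$
Lemma \ref{lem:pin} gives $d(v_{u},1)\leq44\delta$, and therefore
$$
d(\pi(ua_{i}),\rho'(ua_{i}))\leq2\delta+88\delta=90\delta\quad\text{for all }u\in U_{i}.
$$
For $u,u'\in U_{i}$ we have $uu'^{-1}=(ua_{i})(u'a_{i})^{-1}$, so
$$
d(\pi(uu'^{-1}),\rho'(uu'^{-1}))\leq180\delta\leq1 .
$$
Since $\nu_{i}$ is symmetric, $\nu_{i}^{*2n}(U_{i}U_{i}^{-1})\geq1/81$. Lemma \ref{lem:words}, applied to the restrictions of $\pi$ and $\rho'$ to $\Lambda_{i}$, now gives \eqref{eq:three}.

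\emph{\underline{Step 2}}: Suppose that $i\neq i'$ are both exceptional, and put $v=w^{(i')}w^{(i)*}$. For the two indices $l\notin\{i,i'\}$, \eqref{eq:three} gives $d(\pi(a_{l}),v\pi(a_{l})v^{*})<2\eta$. By Lemma \ref{lem:pin}, $d(w^{(i')},w^{(i)})=d(v,1)\leq22\eta$. Using \eqref{eq:three} for the index $i'$ and the generator $a_{i}$, we obtain
$$
d\bigl(\pi(a_{i}),w^{(i)}\rho(a_{i})w^{(i)*}\bigr)<\eta+44\eta .
$$
Together with \eqref{eq:three} for $i$, this shows $\Delta(\pi(a),\rho(a))\leq45\eta<\delta$, a contradiction.
\end{proof}

\section{Automorphism groups of free products}\label{sec:main}

The comparison of exit times makes sense in any topological group.

\begin{lem}\label{lem:exit}
Let $K$ be a topological group, let $\mu$ be a symmetric finitely supported probability measure on $K$, and let $0<\alpha<\beta$. Suppose $D:K\times[0,\infty)\rightarrow[0,\infty)$ has the following properties.
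\begin{itemize}
\item[(a)] For each $j$, the function $t\mapsto D(j,t)$ is continuous, vanishes at $0$, and takes some value which is at least $\beta$.
\item[(b)] $\sup_{j,t}|D(jk,t)-D(j,t)|\rightarrow0$ as $k\rightarrow1$.
\item[(c)] If $D(j,t)\geq\alpha$, then $\mu\{g:D(jg,t)\geq\beta\}\geq2/3$.
\end{itemize}
Then $K$ is not amenable.
\end{lem}

\begin{proof}
Let $\chi$ be $0$ on $[0,\alpha]$, $1$ on $[\beta,\infty)$, and affine on $[\alpha,\beta]$. Set
$$
H_{j}(t)=\max_{0\leq s\leq t}\chi(D(j,s)).
$$
By (a), $H_{j}$ is the distribution function of an atomless probability measure $m_{j}$ on $[0,\infty)$. It is locally constant on the open set $\{t:D(j,t)<\alpha\}$, so $D(j,t)\geq\alpha$ for $m_{j}$-almost every $t$. Define
$$
f(j,j')=\int H_{j'}\,dm_{j}=(m_{j}\times m_{j'})\{(t,t'):t'\leq t\}.
$$
Because the measures are atomless,
\begin{equation}\label{eq:sym}
f(j,j')+f(j',j)=1 .
\end{equation}
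Replacing $j'$ by $j''$ changes $f(j,j')$ by at most $\|H_{j'}-H_{j''}\|_{\infty}$. By \eqref{eq:sym}, the same bound holds in the first variable. For $g\in K$, put $f_{g}(j)=f(j,jg)$. Then
$$
|f_{g}(jk)-f_{g}(j)|\leq\|H_{jk}-H_{j}\|_{\infty}+\|H_{jg(g^{-1}kg)}-H_{jg}\|_{\infty}.
$$
By (b), the right side tends to $0$ uniformly in $j$ as $k\rightarrow1$. Hence $f_{g}\in\mathcal{U}(K)$.

If $D(j,t)\geq\alpha$, then (c) gives $\sum_{g}\mu(g)H_{jg}(t)\geq2/3$. Integrating against $m_{j}$, we get
\begin{equation}\label{eq:twothirds}
\sum_{g}\mu(g)f_{g}(j)\geq\frac23\quad\text{for every }j\in K .
\end{equation}
Suppose $\mathfrak{m}$ is a right-invariant mean on $\mathcal{U}(K)$. Equation \eqref{eq:sym} reads $f_{g}(j)+f_{g^{-1}}(jg)=1$, so $\mathfrak{m}(f_{g})+\mathfrak{m}(f_{g^{-1}})=1$. As $\mu$ is symmetric, $\sum_{g}\mu(g)\mathfrak{m}(f_{g})=1/2$. This contradicts \eqref{eq:twothirds}.
\end{proof}

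Now let $Q$ be any tracial von Neumann algebra with separable predual, possibly $\C$, and let $M=Q*L(\F_{8})$. Write the canonical generators of $\F_{8}$ as two $4$-tuples $a$ and $b$, and identify $\Gamma$ with the group generated by $a$. By Remark \ref{rem:facts}(4), the inclusion $\Gamma\subset U(M)$ is tempered. In particular, $M$ is a $II_{1}$ factor with no nontrivial central sequences. We extend each $g\in\Aut(\Gamma)$ to the automorphism of $M$ which fixes $Q$ and $b$.

\begin{thm}\label{thm:main}
There are a finite set $\Sigma\subset\Aut(\Gamma)$ and an $\varepsilon>0$ with the following property. Let $K$ be a topological group and $\varphi:K\rightarrow\Out(M)$ a continuous homomorphism. Suppose that for every $g\in\Sigma$ there is a $\theta_{g}\in\Aut(M)$ whose class lies in $\varphi(K)$ and which satisfies
$$
\max_{i}\|\theta_{g}(a_{i})-g(a_{i})\|_{2}\leq\varepsilon .
$$
Then $K$ is not amenable. In particular, $\Aut(M)$ and $\Out(M)$ are not amenable.
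\end{thm}

\begin{proof}
Take $n$ from Theorem \ref{thm:expand}. Let $\Sigma$ be the support of $\mu_{n}$ and let $\varepsilon=\delta/(4n+4)$.

\emph{\underline{The path}}: Let $\Phi$ be the distribution function of the semicircle law. We can write $a_{i}=e^{2\pi\sqrt{-1}\,\Phi(s_{i})}$ and $b_{i}=e^{2\pi\sqrt{-1}\,\Phi(s_{i}')}$, where $(s_{i},s_{i}')_{i}$ is a free semicircular family generating $L(\F_{8})$. The law of this family is invariant under rotations \cite{VDN}. Hence there is a continuous $1$-periodic one-parameter group $(r_{t})$ in $\Aut(M)$ which fixes $Q$ and rotates each pair $(s_{i},s_{i}')$ by the angle $2\pi t$, with $r_{1/4}(a)=b$.

By Remark \ref{rem:facts}(3), the representation $\xi\mapsto y\,\xi\,r_{1/4}(y)^{*}$ of $\Gamma$ on $L^{2}(M)$ is a multiple of the regular representation. Suppose that $d(a_{i},wb_{i}w^{*})\leq\eta$ for $i=1,2$. Then $\|a_{i}wb_{i}^{*}-z_{i}w\|_{2}\leq\eta$ for some $z_{i}\in\T$, and Remark \ref{rem:facts}(5) gives $\eta\geq1-\sqrt3/2$. Therefore
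\begin{equation}\label{eq:far}
\Delta(a,b)\geq1-\sqrt3/2>2\delta .
\end{equation}
Choose a dense sequence $(\psi_{m})_{m\geq0}$ in $\Aut(M)$ and define
$$
\gamma_{t}=\psi_{m}r_{t}\psi_{m}^{-1}\quad\text{for } m\leq t\leq m+1 .
$$
This is a continuous path, equal to the identity at every integer.

\emph{\underline{The function $D$}}: For $j\in\Aut(M)$, set
$$
D(j,t)=\Delta\bigl(j(a),\gamma_{t}j(a)\bigr).
$$
This is continuous in $t$ and vanishes at $t=0$. Since automorphisms preserve $\|\cdot\|_{2}$,
\begin{equation}\label{eq:lip}
|D(jk,t)-D(jk',t)|\leq2\max_{i}\|k(a_{i})-k'(a_{i})\|_{2}
\end{equation}
for all $j,k,k'\in\Aut(M)$ and all $t$. We have $D(\psi_{m},m+\frac14)=\Delta(a,b)$. By \eqref{eq:far}, \eqref{eq:lip} and the density of $(\psi_{m})$, every function $D(j,\cdot)$ takes a value greater than $2\delta$. The restriction $j|_{\Gamma}$ is tempered, so Theorem \ref{thm:expand} applies to $\pi=j|_{\Gamma}$ and $\rho=\gamma_{t}j|_{\Gamma}$. It gives
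\begin{equation}\label{eq:expand}
D(j,t)\geq\delta\quad\Longrightarrow\quad\mu_{n}\{g:D(jg,t)\geq2\delta\}\geq\frac23 .
\end{equation}

Replacing $j$ by $\Ad v\circ j$ conjugates the two tuples in $D(j,t)$ by $v$ and $\gamma_{t}(v)$. Thus $D$ descends to $\Out(M)$, and we pull it back to $K$ by $\varphi$. We verify the hypotheses of Lemma \ref{lem:exit} with $\alpha=\delta$ and $\beta=3\delta/2$. Property (a) was shown above. Property (b) follows from \eqref{eq:lip}, since $\Aut(M)\rightarrow\Out(M)$ is open and $\varphi$ is continuous.

\emph{\underline{The measure}}: For $g\in\Sigma$, choose $k_{g}\in K$ such that $\varphi(k_{g})$ is the class of $\theta_{g}$. Let $\mu$ be the law of $k_{g}^{\pm1}$, where $g$ has law $\mu_{n}$ and the sign is uniform and independent of $g$. The word $y=g^{-1}(a_{i})$ has length at most $n+1$, so
$$
\|\theta_{g}^{-1}(a_{i})-g^{-1}(a_{i})\|_{2}=\|g(y)-\theta_{g}(y)\|_{2}\leq(n+1)\varepsilon=\delta/4 .
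$$
By \eqref{eq:lip}, $D(j\theta_{g}^{\pm1},t)\geq D(jg^{\pm1},t)-\delta/2$ for both signs. Since $\mu_{n}$ is symmetric, \eqref{eq:expand} now yields (c). Lemma \ref{lem:exit} shows that $K$ is not amenable.
\end{proof}

\begin{cor}
If $N=L(\F_{r})$ with $1<r\leq\infty$, then $\Aut(N)$ and $\Out(N)$ are not amenable.
\end{cor}

\begin{proof}
Amenability passes to quotients, so it is enough to treat $\Out(N)$. By the compression and free product formulas of Dykema and R\u{a}dulescu \cite{Dy, Ra}, $N\cong M_{k}(\C)\otimes M$ with $M=L(\F_{1+k^{2}(r-1)})$, and for large $k$ we have $M\cong L(\F_{s})*L(\F_{8})$ with $s>1$. Every automorphism of $N$ fixes $M_{k}(\C)$ pointwise after an inner perturbation, and $\id\otimes\theta$ is inner only if $\theta$ is. So $\theta\mapsto\id\otimes\theta$ induces a continuous bijective homomorphism $\Out(M)\rightarrow\Out(N)$. Both groups are Polish, so this is a homeomorphism, and Theorem \ref{thm:main} applies.
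\end{proof}

\begin{cor}
If $N=N_{1}*N_{2}$, where $N_{1}$ and $N_{2}$ are diffuse tracial von Neumann algebras with separable preduals, then $\Aut(N)$ and $\Out(N)$ are not amenable.
\end{cor}

\begin{proof}
Choose Haar unitaries $u_{i}\in N_{i}$. By a theorem of Grabowski and Wirth \cite[Theorem 1.3]{GW}, applied to the word $X_{1}X_{2}$, there are unitaries $v_{1},v_{2}\in N$ such that
$$
N=W^{*}(u_{1}u_{2})*v_{1}N_{1}v_{1}^{*}*v_{2}N_{2}v_{2}^{*}.
$$
Thus $N\cong N*L(\Z)$, and by iteration $N\cong N*L(\F_{8})$. Apply Theorem \ref{thm:main}.
\end{proof}

\begin{cor}
For $4\leq m\leq\infty$, $\Aut(C^{*}_{r}(\F_{m}))$ is not amenable in the point-norm topology.
\end{cor}

\begin{proof}
The trace on $C^{*}_{r}(\F_{m})$ is unique \cite{Pow}, so every automorphism $\theta$ extends to $L(\F_{m})$. Let $M=L(\F_{m})*L(\F_{4})$, with $a$ the first four generators of $\F_{m}$ and $b$ the generators of the second factor. The homomorphism $\theta\mapsto\theta*\id$ into $\Aut(M)$ is continuous and its image contains $\Aut(\Gamma)$. Apply Theorem \ref{thm:main}.
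\end{proof}

\section{Centralizers of Bernoulli shifts}\label{sec:bernoulli}

In the commutative setting, random linear maps take the place of Nielsen moves.

\begin{thm}
Let $G$ be a countable non-amenable group. Let $K$ be the group of measure-preserving automorphisms of $[0,1]^{G}$ which commute with the shift, with the weak topology. Then $K$ is not amenable.
\end{thm}

\begin{proof}
Replace the base by the isomorphic probability space $B=V^{4}\times[0,1]$, where $V=(\Z/2\Z)^{7}$ has the uniform measure. The shift on $B^{G}$ is $(hx)(h')=x(h^{-1}h')$. Write $x_{1}(h),\dots,x_{4}(h)$ for the $V$-coordinates of $x(h)$, and put $c(x)=(x_{1}(1),\dots,x_{4}(1))$.

On the Bernoulli space $\Omega=(B\times B\times[0,1])^{G}$, with points $(x,x',\omega)$, let $x^{t}(h)$ be $x'(h)$ if $\omega(h)<t$ and $x(h)$ otherwise. Each $x^{t}$ has the same law as $x$. Define
$$
D(j,t)=\PP\bigl[c(j^{-1}x)\neq c(j^{-1}x^{t})\bigr].
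$$
We check the hypotheses of Lemma \ref{lem:exit} with $\alpha=1/4$ and $\beta=1/2$. Approximating $c\circ j^{-1}$ by functions of finitely many coordinates shows that $D$ is continuous in $t$. Also $D(j,0)=0$ and $D(j,1)=1-|V|^{-4}$, which gives (a). Property (b) follows from $|D(jk,t)-D(j,t)|\leq2\,\PP[c(k^{-1}x)\neq c(x)]$.

Since $G$ is not amenable, it carries a finitely supported probability measure $\kappa$ with $\|\lambda(\kappa)\|\leq1/160$ \cite{Ke}. Let $S$ be its support. The representation of $G$ on $L^{2}(\Omega)\ominus\C1$ is contained in a multiple of $\lambda$, so $\|\sum_{s}\kappa(s)1_{sE}-\PP(E)\|_{2}\leq1/160$ for every event $E\subset\Omega$. Chebyshev's inequality gives
\begin{equation}\label{eq:cover}
\PP(E)\geq\frac1{16}\quad\Longrightarrow\quad\PP\Bigl(\bigcup_{s\in S}sE\Bigr)\geq\frac{99}{100}.
\end{equation}
For $1\leq i\leq4$ and a linear map $A:V^{3|S|}\rightarrow V$, let $g_{i,A}\in K$ replace each $x_{i}(h)$ by
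$$
x_{i}(h)+A\bigl((x_{l}(hs))_{l\neq i,\,s\in S}\bigr)
$$
and leave all other coordinates alone. Let $\mu$ be the law of $g_{i,A}$ for uniform $i$ and $A$. Each $g_{i,A}$ is an involution, so $\mu$ is symmetric.

Suppose $D(j,t)\geq1/4$, and put $y=j^{-1}x$ and $y'=j^{-1}x^{t}$. For some $l$, the event $E=\{y_{l}(1)\neq y'_{l}(1)\}$ has probability at least $1/16$. As $j$ commutes with the shift, $sE=\{y_{l}(s)\neq y'_{l}(s)\}$. Fix $i\neq l$. At a point of $\bigcup_{s\in S}sE$, the vectors to which $A$ is applied at $h=1$ are different for $y$ and $y'$. So at such a point, $c(g_{i,A}y)=c(g_{i,A}y')$ for at most a fraction $2^{-7}$ of the maps $A$. By \eqref{eq:cover}, the average of $1-D(jg_{i,A},t)$ over $A$ is at most $\frac1{100}+2^{-7}<\frac1{50}$. Markov's inequality shows that $D(jg_{i,A},t)\geq1/2$ for at least a fraction $24/25$ of the maps $A$. There are three such indices $i$, and $\frac34\cdot\frac{24}{25}>\frac23$. This proves (c).
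\end{proof}

\end{document}
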